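\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ii}{\mathrm i}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\tG}{\widetilde G}
\newcommand{\hG}{\widehat G}

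\title{Extreme eigenvalues of the log-concave ensemble in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an $M\times N$ matrix with i.i.d.\ isotropic log-concave columns, and let $n=\min(M,N)$. We show that each singular value of $X$ is distributed as in the Gaussian case, up to a displacement of $n^{-1/2+\epsilon}$. No symmetry of the columns and no relation between $M$ and $N$ is assumed. As a consequence, the largest eigenvalue of $XX^T$ is within Kolmogorov distance $n^{-1/3+\epsilon}$ of its Wishart counterpart, and the exponent $1/3$ is optimal. We also prove that the smallest eigenvalue is universal for all $M$ and $N$: at the soft edge, at the hard edge, and throughout the transition. The main tool is a local law for traceless tensors, proved by adding the columns one at a time.
\end{abstract}

\maketitle

\section{Introduction and main results}

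\subsection{Background and matrix model}
Let $q_1,\dots,q_N$ be independent samples from an isotropic log-concave measure $\mu$ on $\R^M$, such as the uniform measure on an isotropic convex body. We study
\[
X=(q_1,\dots,q_N),\qquad H=XX^T=\sum_{i=1}^Nq_iq_i^T .
\]
The sample covariance matrix is $H/N$. We omit the factor $1/N$ because $M$ and $N$ will be unrelated. Put $n=M\wedge N$, and let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $X$. The nonzero eigenvalues of $H$ are the $\sigma_j^2$.

The model comes from a sampling question of Kannan, Lov\'asz and Simonovits \cite{KLS}, which was answered in \cite{ALPT}. The Marchenko--Pastur (MP) law was proved in \cite{PP}, the convergence of the extreme eigenvalues in \cite{CT}, and bounds on $\sigma_n$ for square matrices in \cite{AGLPT}.

Fluctuations were first obtained by Bao and Xu \cite{BX}. For $M/N\to y\in(0,\infty)\setminus\{1\}$ they proved spectral rigidity and, when $\mu$ is unconditional, the Tracy--Widom law for $\sigma_1^2$. Local laws for columns with concentrated quadratic forms were then established in \cite{FMPW,MM}. Building on these, Chen and Lyu \cite{CL} removed the unconditionality assumption. Their theorem allows a general population covariance and needs only concentration of quadratic forms. It is a limit theorem in the same regime of $M/N$ as \cite{BX}, and the Green function comparison behind it has an error $N^{-1/6+\epsilon}$.

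These works leave three questions. What is the true rate of convergence? What happens when $M\ll N$, which is the regime where $H/N$ is a good estimator, or when $M\gg N$? What is the law of the smallest eigenvalue when $M/N\to1$? For independent entries, the rate $N^{-1/3+\epsilon}$ for $M\asymp N$ is due to Schnelli and Xu \cite{SX}, and the range $\log M\asymp\log N$ is treated in \cite{BKYY}. The smallest eigenvalue is treated in \cite{FS} for $M/N$ away from $1$, and in \cite{TV} at the hard edge. We answer the three questions for the log-concave ensemble.

\subsection{Main results}

\begin{assumption}\label{ass}
The columns of $X$ are i.i.d. Their law $\mu$ has a log-concave density on $\R^M$, mean zero and identity covariance. The integers $M$ and $N$ are arbitrary.
\end{assumption}

Let $\sigma_j^w$ be the singular values of an $M\times N$ matrix with i.i.d.\ standard Gaussian entries. We write $d_K$ for the Kolmogorov distance, and
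\[
\sigma_\pm=|\sqrt M\pm\sqrt N|,\qquad d=|M-N|,\qquad n_-=\min(n,d+1).
\]
None of the constants below depends on $M$, $N$ or $\mu$.

\begin{thm}[Comparison with the Wishart ensemble]\label{thm:main}
Fix $R\in\mathbb N$ and $\epsilon,D>0$. Under Assumption \ref{ass}, for all $j_1,\dots,j_R\le n$ and $x_1,\dots,x_R\in\R$,
\[
\Big|\PP\big(\sigma_{j_t}\le x_t\text{ for all }t\big)-\PP\big(\sigma^w_{j_t}\le x_t\text{ for all }t\big)\Big|
\le C\sum_{t=1}^R\PP\big(|\sigma^w_{j_t}-x_t|\le n^{-1/2+\epsilon}\big)+Cn^{-D}.
\]
\end{thm}

In particular, every rigidity estimate for Wishart matrices holds for $X$, with an additional error $n^{-1/2+\epsilon}$. At the upper edge the fluctuations have size $n^{-1/6}$, and we obtain the following.

\begin{thm}[Largest eigenvalue]\label{thm:large}
Fix $R\in\mathbb N$ and $\epsilon>0$.

(i) Under Assumption \ref{ass},
\[
\sup_{x\in\R^R}\Big|\PP\big(\sigma_j\le x_j\text{ for }j\le R\big)-\PP\big(\sigma^w_j\le x_j\text{ for }j\le R\big)\Big|\le Cn^{-1/3+\epsilon}.
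\]

(ii) If $M=N$ is large and $\mu$ is uniform on the isotropic Euclidean ball, then $d_K(\sigma_1,\sigma_1^w)\ge n^{-1/3-\epsilon}$.
\end{thm}

Thus the exponent $1/3$ in (i), and with it the exponent $1/2$ in Theorem \ref{thm:main}, cannot be improved.

\begin{thm}[Smallest eigenvalue]\label{thm:small}
Fix $\epsilon>0$. Under Assumption \ref{ass},
\[
d_K(\sigma_n,\sigma_n^w)\le C\min\big\{n^{\epsilon}n_-^{-1/3},\,n^{-1/700}\big\}.
\]
\end{thm}

Together with the known Gaussian limits, these theorems identify the limit laws in every regime.

\begin{corollary}\label{cor}
Let Assumption \ref{ass} hold and let $n\to\infty$. Then
\[
\frac{\sigma_1^2-\sigma_+^2}{\sigma_+(M^{-1/2}+N^{-1/2})^{1/3}}\Rightarrow\mathrm{TW}_1,
\qquad\text{and, if }d\to\infty,\qquad
\frac{\sigma_-^2-\sigma_n^2}{\sigma_-|M^{-1/2}-N^{-1/2}|^{1/3}}\Rightarrow\mathrm{TW}_1 .
\]
If $d$ is fixed, $n\sigma_n^2$ converges to the hard edge law of the real Wishart ensemble. For $d=0$ this means $\PP(n\sigma_n^2\le x)\to1-e^{-x/2-\sqrt x}$.
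\end{corollary}

\begin{remark}
We use only two properties of $\mu$ besides isotropy: it has a density, and it satisfies a Poincar\'e inequality. The second is the KLS conjecture, proved in the recent preprint \cite{BKL}. The results therefore hold for any isotropic law with these two properties, with constants depending on the Poincar\'e constant.
\end{remark}

\begin{remark}
We do not obtain the optimal rate near the hard edge, and the exponent $1/700$ has not been optimized. In the bulk, Theorem \ref{thm:main} gives rigidity but does not resolve individual gaps. Spiked models, general population covariances and the wider class of columns in \cite{CL} are not treated.
\end{remark}

\subsection{Proof strategy}
We replace the columns by Gaussian ones, one at a time, as in \cite{PY,BX,CL}, but we do not use Dyson Brownian motion. As in \cite{SX}, we smooth below the eigenvalue spacing and bound the error by a small probability of the kind being estimated. On this scale, cumulants of $\mu$ of every order contribute. They appear contracted with Green functions, and we need each such term to be $O(1/N)$.

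The new input is Theorem \ref{thm:tensor}. It bounds the contraction of any traceless symmetric tensor with Green functions by the Hilbert--Schmidt norm of the tensor. For tensors of order one this is a form of isotropic delocalization. For order two it is a form of eigenstate thermalization, proved for Wigner matrices in \cite{CES} and recently for sample covariance matrices in \cite{ETH}. From \cite{CES} and its sequels we take the idea of reducing products of Green functions to their imaginary parts.

To prove Theorem \ref{thm:tensor}, we add the columns one at a time and move the spectral parameter so that the MP Stieltjes transform stays constant. This combines the rank-one updates of \cite{BSS,SV,CT} with the method of characteristics \cite{HL,SW}. The same flow gives a short proof of the local MP law that is uniform in $M$ and $N$. At the hard edge we use the sampling argument of Tao and Vu \cite{TV}, and Theorem \ref{thm:tensor} supplies the central limit theorem that it requires.

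\subsection{Notations and conventions}
The large parameter is $n$, and we may assume that it exceeds any given constant. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $n^{-D}$, for every fixed $D$ and all large $n$. We write $\xi\prec\zeta$ if $|\xi|\le n^\epsilon\zeta$ w.h.p.\ for every fixed $\epsilon>0$. These statements are uniform in $M,N,\mu$. Constants $C,c$ may depend on fixed exponents and orders.

For matrices and tensors, $\|\cdot\|$ is the \emph{Hilbert--Schmidt} norm and $\langle\cdot,\cdot\rangle$ is the bilinear pairing. The operator norm is $\|\cdot\|_\op$, and $\|\xi\|_p=(\E\|\xi\|^p)^{1/p}$. For a symmetric tensor $K$, $\tr K$ is the contraction of two indices. We call $K$ \emph{traceless} if $\tr K=0$ or its order is at most one.

\subsection{Organization}
Section \ref{sec:prelim} collects preliminary facts, whose proofs are in the appendix. Sections \ref{sec:local} and \ref{sec:tensor} contain the two local laws. Theorem \ref{thm:main} is proved in Section \ref{sec:comp}, and the remaining results in Section \ref{sec:ext}.

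\section{Preliminaries}\label{sec:prelim}

\subsection{Log-concave vectors}
Let $q$ be isotropic and log-concave in $\R^M$.

\begin{thm}[{\cite[Theorem 1.1]{BKL}}]\label{thm:KLS}
There is a universal constant $C$ such that $\operatorname{Var}f(q)\le C\,\E|\nabla f(q)|^2$ for all locally Lipschitz $f$ with $\E f(q)^2<\infty$.
\end{thm}

\begin{lemma}\label{lem:poly}
Let $f$ be a polynomial of degree at most $r$ with values in a Euclidean space. For fixed $r$ and $p\geq 2$,
\[
\|f(q)-\E f(q)\|_p\le C\sum_{i=1}^r\|\E\nabla^if(q)\|.
\]
In particular, $\|q^TAq-\Tr A\|_p\le C\|A\|$ for every matrix $A$.
\end{lemma}

Let $\kappa_r$ be the $r$-th cumulant tensor of $q$.

\begin{lemma}\label{lem:cum}
For fixed $r\ge3$ we have $\kappa_r=\sum_{0\le l\le r/2}\operatorname{Sym}(I^{\otimes l}\otimes K_{r,l})$, where $K_{r,l}$ is symmetric and traceless of order $r-2l$, and
\[
\|K_{r,0}\|\le CM^{1/2},\qquad \|K_{r,l}\|\le CM^{-l/2}\quad(l\ge1).
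\]
\end{lemma}

By the moment-cumulant formula, $\E q^{\otimes j}$ is a bounded linear combination of tensor products, with permuted indices, of copies of $I$ and of the $K_{r,l}$ with $r\le j$. We also note that
\begin{equation}\label{eq:mom}
\|K_{r,l}\|\le CM^{(r-2l)/6},\qquad \|\E q^{\otimes j}\|\le CM^{j/4}.
\end{equation}

\subsection{The MP law}
For $0\le k\le N$ let $H_k=\sum_{i\le k}q_iq_i^T$ and $G_k(z)=(H_k-z)^{-1}$. Let $\nu_k$ be the MP law for an $M\times k$ matrix, normalized to have mass $M$. It has an atom of mass $(M-k)_+$ at zero. In the variable $\sigma=\sqrt\lambda$, the rest has density
\begin{equation}\label{eq:dens}
\frac1{\pi\sigma}\sqrt{(\sigma_{k,+}^2-\sigma^2)(\sigma^2-\sigma_{k,-}^2)}\quad\text{on }[\sigma_{k,-},\sigma_{k,+}],\qquad \sigma_{k,\pm}=|\sqrt M\pm\sqrt k|.
\end{equation}
For $z=E+\ii\eta\in\C^+$, the transform $m=m_k(z)=M^{-1}\int(\lambda-z)^{-1}\nu_k(d\lambda)$ is the unique solution in $\C^+$ of
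\begin{equation}\label{eq:sc}
z=-\frac1m+kb,\qquad b=\frac1{1+Mm}.
\end{equation}
We use two parameters,
\[
\ell=\ell_k(z)=M\eta\im m=\int\frac{\eta^2\,\nu_k(d\lambda)}{(\lambda-E)^2+\eta^2},\qquad s=\frac{\eta}{|\im b|}.
\]
The first increases from its value at $\eta=0$ to $M$ as $\eta$ grows. Since $\im b=-M|b|^2\im m$, the imaginary part of \eqref{eq:sc} gives
\begin{equation}\label{eq:id}
\frac{|b|}\eta=\frac1{\sqrt{s\ell}},\qquad \ell\le s,\qquad M|mb|^2=\frac1{s+k},\qquad |1-b|=M|mb|.
\end{equation}
In the lower half-plane we put $\eta=|\im z|$, extend $m$ and $b$ by conjugation, and extend $\ell$ and $s$ by symmetry.

\begin{lemma}\label{lem:m}
(i) If $y\ge\eta$, then $|m(E+\ii y)|\le C|m(E+\ii\eta)|$.

(ii) For $z,z'\notin\R$, the ratios $|m(z)|/|m(z')|$ and $|\im m(z)|/|\im m(z')|$, and their inverses, are at most $(|z-z'|+2\eta')^2/(\eta\eta')$.
\end{lemma}

\subsection{The Wishart ensemble}

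\begin{lemma}\label{lem:gauss}
(i) W.h.p., $\sigma_--\frac12\log n<\sigma_n^w\le\sigma_1^w<\sigma_++\frac12\log n$. There is $c_0\in(0,\frac12)$ such that $\sigma_n^w>2c_0\sigma_-$ w.h.p.\ whenever $\sigma_-\ge n^{-1/2+\epsilon}$.

(ii) Corollary \ref{cor} holds for the Gaussian ensemble.

(iii) For fixed $j$, the density of $\sigma_j^w$ is at most $Cn^{1/6}$, and $|\sigma_1^w-\sigma_+|\prec n^{-1/6}$. The density of $\sigma_n^w$ is at most $Cn^{1/2}n_-^{-1/3}$, and $\E\sigma_n^w\le C(d+1)n^{-1/2}$.
\end{lemma}

\section{Local MP law}\label{sec:local}

In this section and the next, the columns are independent, and each has either the law $\mu$ or the standard Gaussian law. For $M\asymp N$ and $z$ away from zero, the following estimate is known \cite{PY,BX,FMPW}. We need it without these restrictions.

\begin{thm}[Local MP law]\label{thm:local}
Uniformly in $0\le k\le N$ and $z\in\C^+$,
\[
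|\Tr G_k(z)-Mm_k(z)|\prec1/\eta .
\]
\end{thm}

\subsection{Characteristics}
Fix a small $\epsilon>0$, a time $k_0\le N$ and a point $z$ with $\ell_{k_0}(z)\ge n^\epsilon$. Let $m,b$ be the values at $(k_0,z)$. The \emph{characteristic} ending at $z$ is
\[
z_k=z-(k_0-k)b,\qquad 0\le k\le k_0 .
\]
By \eqref{eq:sc}, $m_k(z_k)=m$ for all $k$. Write $\eta_k,\ell_k,s_k$ for the parameters at $(k,z_k)$. Then $s_k=s_{k_0}+k_0-k$, and $\eta_k$ and $\ell_k$ are proportional to $s_k$. Since $\ell_0\le M$ and $s_{k_0}\ge\ell_{k_0}\ge n^\epsilon$, we have $s_0/s_{k_0}\le n+1$. Hence
\begin{equation}\label{eq:sum}
\sum_{k<k_0}s_k^{-1}\le C\log n,\qquad \sum_{k<k_0}s_k^{-p}\le n^{-\epsilon(p-1)}\quad(p\ge2).
\end{equation}
Put $Y_k=\eta_k(\Tr G_k(z_k)-Mm)$, so that $Y_0=0$. We call the time $k$ \emph{regular} if $|Y_k|\le n^{\epsilon/2}$.

Fix a regular $k<k_0$, condition on $H_k$, and drop the index $k$. Set $q=q_{k+1}$ and
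\[
G=G_k(z_k),\quad \tG=G_k(z_{k+1})=G(1-bG)^{-1},\quad \zeta=b(q^T\tG q-Mm),\quad \chi=\frac{\zeta}{1+\zeta}\mathbf 1_{|\zeta|\le1/2}.
\]
We have $1+q^T\tG q=(1+\zeta)/b$. On the event $|\zeta|\le1/2$, the Sherman--Morrison formula gives
\begin{equation}\label{eq:step}
G_{k+1}(z_{k+1})-G=b\,\tG\big(I-bG-(1-\chi)qq^T\big)\tG .
\end{equation}
By \eqref{eq:id} and the identity $\eta\|G\|^2=\im\Tr G$,
\begin{equation}\label{eq:bG}
\|bG\|_\op\le\frac1\ell,\qquad \|bG\|^2=\frac1s\Big(1+\frac{\im Y}\ell\Big),\qquad \frac{|bY|}\eta\le s^{-1/2}.
\end{equation}
Now $\zeta=b(q^T\tG q-\Tr\tG)+bY/\eta+b^2\Tr G\tG$ and $|\chi-\zeta|\le2|\zeta|^2$. So Lemma \ref{lem:poly} yields
\begin{equation}\label{eq:chi}
\|\zeta\|_p+\|\chi\|_p\le Cs^{-1/2},\qquad \E\chi=bY/\eta+O(1/s).
\end{equation}

Whenever we follow a characteristic, we stop at the first irregular time, or just after the first step with $|\zeta|>1/2$. We use the right side of \eqref{eq:step} as the increment in every step before stopping. By \eqref{eq:sum} and \eqref{eq:chi}, w.h.p.\ no step with $|\zeta|>1/2$ occurs, and the stopped process is then the true one.

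\subsection{Proof of Theorem \ref{thm:local}}
Let $W=b(q^T\tG^2q-\Tr\tG^2)$. The trace of \eqref{eq:step} is
\[
-b^2\Tr G\tG^2-W+\chi W+\chi\,b\Tr\tG^2 .
\]
By \eqref{eq:id}, \eqref{eq:bG} and Lemma \ref{lem:poly},
\[
|b^2\Tr G\tG^2|\le\frac C{s\eta},\qquad \|W\|_p\le\frac C{\sqrt s\,\eta},\qquad |b\Tr\tG^2|\le\frac{C|b|\ell}{\eta^2}\le\frac C\eta .
\]
The conditional mean of the trace is therefore $\eta^{-1}\big(Yb^2\Tr\tG^2+O(1/s)\big)$. Moreover,
\[
|Yb^2\Tr\tG^2|\le\frac{|Y|}s\Big(1+\frac{C(1+|Y|)}\ell\Big)\le\frac{|Y|+C}s,
\]
because $|Y|^2\le\ell$. Since $\eta_{k+1}=(1-1/s)\eta$, we obtain, conditionally on $H_k$,
\[
|\E Y_{k+1}|\le|Y_k|+C/s_k,\qquad \|Y_{k+1}-\E Y_{k+1}\|_p\le Cs_k^{-1/2}.
\]
Let $U_k=(\log^2n+|Y_k|^2)^p$ for an integer $p$. A second order Taylor expansion gives
\[
\E[U_{k+1}\mid H_k]\le\Big(1+\frac C{s_k\log n}\Big)U_k .
\]
By \eqref{eq:sum}, the stopped process has $\E U\le C\log^{2p}n$. As $p$ is arbitrary, w.h.p.\ all times $k\le k_0$ are regular.

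It remains to treat $z$ with $\ell(z)<n^\epsilon$. Choose $\tilde z=E+\ii\tilde\eta$ with $\ell(\tilde z)=n^\epsilon$. For real $\lambda$,
\[
\Big|\frac1{\lambda-z}-\frac1{\lambda-\tilde z}\Big|\le\frac1\eta\cdot\frac{\tilde\eta^2}{|\lambda-\tilde z|^2}.
\]
So w.h.p.\ both $\Tr G$ and $Mm$ change by at most $2n^\epsilon/\eta$ between $\tilde z$ and $z$. Since $\epsilon$ is arbitrary, the theorem follows. \qed

\section{A local law for traceless tensors}\label{sec:tensor}

In this section $M\vee N\le n^{C_0}$ for a fixed $C_0$, and $\epsilon\in(0,1/10)$ is fixed. At time $k$ and for $z\notin\R$, define
\[
\omega=|\im m|+n^\epsilon M^{-1/6}|m|,\qquad S(z)=\frac{G-mI}\omega,\qquad \hG(z)=\sqrt{\frac\eta\omega}\,G,\qquad P(z)=\hG\hG^*=\frac{|\im G|}\omega .
\]
The weight $\omega$ is constant along characteristics. Let $\cD_k=\{z:\ell_k(z)\ge n^\epsilon,\ \eta\ge1/n\}$. A characteristic that ends in $\cD_{k_0}$ lies in $\cD_k$ at each earlier time $k$.

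We introduce two random sets of complex $M\times M$ matrices.
\begin{itemize}
\item $\cB_k$ consists of all $B$ such that $BB^*\le P$ for some $P$ in the closed convex hull of $\{P(z):z\in\cD_k\}$.
\item $\cL_k$ is the closed absolutely convex hull of the $S(z)$ with $z\in\cD_k$, the multiples of $I$, and the matrices $BUB'^T$ with $B,B'\in\cB_k$ and $\|U\|\le1$.
\end{itemize}
Both are invariant under complex conjugation. If $B\in\cB_k$ and $\|U\|_\op\le1$, then $BU\in\cB_k$.

For a symmetric tensor $K$ of order $2l+a$, let $K[L;B]=K[L_1,\dots,L_l;B_1,\dots,B_a]$ be the tensor of order $a$ given by
\[
(v_1,\dots,v_a)\mapsto\langle K,\ L_1\otimes\dots\otimes L_l\otimes B_1v_1\otimes\dots\otimes B_av_a\rangle .
\]
We also allow $B_j$ to be a single column.

\begin{thm}[Tensor local law]\label{thm:tensor}
Let $K$ be a deterministic, real, symmetric, traceless tensor of fixed order $r_0$. Then w.h.p., for all $k\le N$, all $l,a$ with $2l+a=r_0$, and all $L_i\in\cL_k$ and $B_j\in\cB_k$,
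\[
\|K[L_1,\dots,L_l;B_1,\dots,B_a]\|\le2\|K\| .
\]
\end{thm}

\subsection{Proof of Theorem \ref{thm:tensor}}
Let $\cF$ consist of $K$ and of the nonzero $K_{r,l}$ of $\mu$ that have positive order and $r\le r_0$, all normalized to have norm one. From now on $K$ is any member of $\cF$. For $w_1,\dots,w_{l+a}\in\cD_k$ put
\[
\Phi=\big\|K[S(w_1),\dots,S(w_l);\hG(w_{l+1}),\dots,\hG(w_{l+a})]\big\|^2 .
\]
We call the time $k$ \emph{good} if all these quantities are at most $2$.

The norm $\|K[L;B]\|$ is a seminorm in each $L_i$, and it vanishes when $L_i=I$. Its square is a linear and increasing function of each $B_jB_j^*$. If $L_i=BUB'^T$ with $\|U\|\le1$, then removing $L_i$ and inserting the two arguments $B,B'$ can only increase the norm, by the Cauchy--Schwarz inequality. So at a good time
\begin{equation}\label{eq:good}
\|K[L;B]\|\le\sqrt2\qquad\text{for all }K\in\cF,\ L_i\in\cL_k,\ B_j\in\cB_k .
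\end{equation}
We must show that w.h.p.\ all times are good.

Fix $k_0$ and a tuple of points in $\cD_{k_0}$, and let each point follow its characteristic. A subscript $i$ now refers to the $i$-th characteristic, at the current time. Put
\[
\theta_i=n^{-\epsilon/4}s_i^{-1/2}.
\]

\begin{lemma}\label{lem:step}
Suppose that $k<k_0$ is good, and regular for each of these characteristics. Let $\Delta\Phi$ be the increment of $\Phi$ computed from \eqref{eq:step}. Then, conditionally on $H_k$,
\[
\|\Delta\Phi\|_p\le C\sum_i\theta_i,\qquad |\E\Delta\Phi|\le C\sum_i\theta_is_i^{-1/2}.
\]
\end{lemma}

We prove the lemma below. At time zero, $S=0$ and $P\le I$, so $\Phi\le1$. Stop the process as in Section \ref{sec:local}, and also at the first time that is not good. By Lemma \ref{lem:step}, \eqref{eq:sum} and Burkholder's inequality, the total change of $\Phi$ has $L^p$ norm at most $Cn^{-\epsilon/4}\log n$. All times are regular w.h.p. So the following holds w.h.p.: if all times before $k_0$ are good, then $\Phi\le3/2$ at time $k_0$.

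We pass from one tuple to all tuples by a net. On $\cD_k$ we have $1/(\eta\omega)\le M$ and $\eta\ge1/n$. Hence $S$, $P$ and their derivatives in $z$ are bounded by a power of $n$. W.h.p.\ $\|H_N\|_\op\le2MN$. Let $\rho$ be a sufficiently large power of $n$. For $|z|\ge\rho$ we have $\omega\ge M^{-1/6}/(2|z|)$, and therefore
\[
\|S(z)\|\le n^C/\rho,\qquad P(z)\le(1+o(1))I\le(1+o(1))P(\ii\rho).
\]
It thus suffices to have $\Phi\le3/2$ on a deterministic net in $\cD_{k_0}\cap\{|z|\le\rho\}$ of polynomial size. A union bound and induction on $k_0$ finish the proof. \qed

\subsection{Proof of Lemma \ref{lem:step}}
We drop the index $k$ from $\cB,\cL,\cD$. We first express $|G|$ and products of two Green functions in terms of $\cB$ and $\cL$.

\begin{lemma}\label{lem:red}
Let $z,z'\in\cD$.

(i) $|G(z)|^{1/2}\in C(|m|\log n)^{1/2}\cB$.

(ii) If $\eta'^2\|G(z')\|^2\le2\ell'$, then $\hG(z)\hG(z')\in C(\ell\wedge\ell')^{1/4}\cL$.
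\end{lemma}

\begin{proof}
(i) We may take $z\in\C^+$. Let $J$ be minimal with $2^J\eta\ge1/|m|$. Then $J\le C\log n$, since $M\eta|m|\ge\ell\ge1$. By the spectral theorem,
\[
|G(z)|\le C\sum_{j=0}^J\im G(E+\ii2^j\eta)+|m|I .
\]
These points lie in $\cD$, and their weights $\omega$ are at most $C|m|$ by Lemma \ref{lem:m}(i). Also $I\le2\lim_{y\to\infty}P(\ii y)$. The claim follows.

(ii) Let $\delta=(\ell\wedge\ell')^{-1/4}$. If $z\ne z'$, then up to a multiple of $I$,
\[
\hG(z)\hG(z')=\sqrt{\frac{\eta\eta'}{\omega\omega'}}\ \frac{\omega S(z)-\omega'S(z')}{z-z'} .
\]
By Lemma \ref{lem:m}(ii), both coefficients are at most $1+2\eta'/|z-z'|$. This settles the case $|z-z'|\ge\delta\eta'$.

Otherwise, let $z''$ be obtained by moving $z'$ vertically away from the real axis by $2\delta\eta'$. Then $|z-z''|\ge\delta\eta'$, and $\eta,\omega,\ell$ are comparable at the three points. Write
\[
G(z)G(z')=G(z)G(z'')+G(z)UG(z'),\qquad U=(z'-z'')G(z'').
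\]
The first term is handled as above. For the second, $\|U\|\le2\delta\eta'\|G(z')\|\le C\delta\sqrt{\ell'}\le C/\delta$.
\end{proof}

Put $V_i=\sqrt{b_i/\omega_i}\,\tG_i$, with either square root. By \eqref{eq:step},
\begin{equation}\label{eq:dS}
\Delta S_i=V_i\big(I-b_iG_i-(1-\chi_i)qq^T\big)V_i,\qquad \Delta P_i=\pm\frac{\Delta S_i-\overline{\Delta S_i}}{2\ii}.
\end{equation}
The matrix $\overline{\Delta S_i}$ has the same form, for the conjugate characteristic. We claim that
\begin{equation}\label{eq:V}
V_i\in C\theta_i^{1/2}\cB,\qquad V_iV_j\in C(\theta_i\theta_j)^{1/2}\cL,\qquad V_i=CM^{-1/6}\theta_i^{1/2}BB'^T\ \text{ with }B,B'\in\cB .
\end{equation}
Indeed, $V_i$ equals $(s_i\ell_i)^{-1/4}\hG_i(1-b_iG_i)^{-1}$ up to a phase, which gives the first claim. The second follows from Lemma \ref{lem:red}(ii), because $(1-b_iG_i)^{-1}(1-b_jG_j)^{-1}-I$ has bounded Hilbert--Schmidt norm by \eqref{eq:bG}. The third follows from Lemma \ref{lem:red}(i), because by \eqref{eq:id}
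\[
\frac{|b|}\omega|m|^2\log^2n\le|mb|M^{1/6}n^{-\epsilon}\log^2n\le M^{-1/3}s^{-1/2}n^{-\epsilon}\log^2n\le CM^{-1/3}\theta .
\]

Next we show that, for $K\in\cF$ and for arguments $L$ in $\cL$ and $B$ in $\cB$,
\begin{equation}\label{eq:hit}
\big\|K[L;B,V_{i_1}q,\dots,V_{i_j}q]\big\|_p\le C(\theta_{i_1}\cdots\theta_{i_j})^{1/2}.
\end{equation}
Apply Lemma \ref{lem:poly} to this polynomial in $q$, and expand the moment tensors by Lemma \ref{lem:cum}. In each resulting term, a factor $V_iq$ is used in one of three ways.
\begin{enumerate}
\item It is differentiated. It then becomes the argument $V_i$, and the first part of \eqref{eq:V} applies.
\item It is paired with another factor $V_jq$ through $I$. The two become the argument $V_iV_j$, and the second part of \eqref{eq:V} applies.
\item It is one of $t$ factors contracted with a tensor $K_{r,l}$ of order $t$. By \eqref{eq:mom}, $K_{r,l}=O(M^{t/6})K'$ with $K'\in\cF$. Use the third part of \eqref{eq:V}, placing each $B$ on $K$ and each $B'$ on $K'$. The powers of $M$ cancel, and $\|K'[\,;B'_1,\dots,B'_t]\|\le\sqrt2$ by \eqref{eq:good}.
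\end{enumerate}
The Cauchy--Schwarz inequality and \eqref{eq:good} for $K$ now give \eqref{eq:hit}.

The quantity $\Phi$ is multilinear in the $2l+a$ matrices $S_i,\overline{S_i},P_j$. If we substitute $L_i,L_i',B_jB_j'^T$ for them, its value is $\langle K[L;B],K[L';B']\rangle$. The increment $\Delta\Phi$ is a sum over nonempty sets $J$ of these slots. In the term for $J$, the matrices in $J$ are replaced by their increments \eqref{eq:dS}.

Consider the part $V_i(I-b_iG_i)V_i$ of an increment. By \eqref{eq:V} and \eqref{eq:bG}, it lies in $C\theta_i\cL$, and it is also a product of two matrices from $C\theta_i^{1/2}\cB$. So it costs a factor $C\theta_i$ in either type of slot. The remaining part supplies two arguments $V_iq$ and the bounded scalar $1-\chi_i$. By \eqref{eq:hit} and H\"older's inequality, the term for $J$ has $L^p$ norm at most $C\prod_{i\in J}\theta_i$. This proves the first bound, and it bounds the mean of the terms with $|J|\ge2$.

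If $J$ is a single slot, the part $I-qq^T$ has mean zero. The parts $b_iG_i$ and $\chi_iqq^T$ each gain a factor $Cs_i^{-1/2}$, by \eqref{eq:bG} and \eqref{eq:chi}. This proves the second bound. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:comp}

We fix $\epsilon\in(0,1/100)$ and prove the theorem with $4\epsilon$ in place of $\epsilon$. Put
\[
h=n^{-1/2+\epsilon},\quad h'=n^\epsilon h,\quad x_-=\max\{h,\ c_0\sigma_-,\ \sigma_--\log n\},\quad x_+=\sigma_++\log n,\quad \cX=[x_-,x_+].
\]
Let $\PP_i$ and $\E_i$ refer to the ensemble whose first $i$ columns have law $\mu$ and whose other columns are Gaussian.

\subsection{Smoothing}
Fix an integer $a_0>1/\epsilon$. Let $\varrho$ be the probability density proportional to $\prod_{a=1}^{a_0}(u^2+a^2)^{-1}$. By partial fractions, $\varrho(u)=\pi^{-1}\sum_ac_a\,a/(u^2+a^2)$ with real $c_a$ that sum to one. For $x\in\cX$ define $z_a=x^2+\ii axh$ and
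\[
f_x(\lambda)=\int_{-\infty}^{(\lambda-x^2)/(xh)}\varrho(u)\,du=1+\frac1\pi\sum_ac_a\arg(\lambda-z_a),\qquad \cN_x=\sum_{j\le n}f_x(\sigma_j^2).
\]
If $\sigma\ge0$ and $|\sigma-x|\ge h'$, then $|\sigma^2-x^2|\ge n^\epsilon xh$. In that case $|f_x(\sigma^2)-\mathbf 1_{\sigma>x}|=o(1/n)$. Consequently
\begin{equation}\label{eq:count}
\sigma_j<x-h'\ \Rightarrow\ \cN_x-j+1<\tfrac14,\qquad \sigma_j>x+h'\ \Rightarrow\ \cN_x-j+1>\tfrac34 .
\end{equation}
Fix a smooth $F:\R\to[0,1]$ that equals $1$ on $(-\infty,1/3]$ and $0$ on $[2/3,\infty)$. Put $\Theta_{j,x}=F(\cN_x-j+1)$. Then $\Theta_{j,x}=\mathbf 1_{\sigma_j\le x}$ unless $|\sigma_j-x|\le h'$. Finally, set $p_i(j,x)=\PP_i(|\sigma_j-x|\le h')$.

\begin{prop}[Green function comparison]\label{prop:comp}
Suppose that $N\le n^{C_0}$ for a fixed $C_0$. Let $x_1,\dots,x_R\in\cX$ and $\Theta=\prod_t\Theta_{j_t,x_t}$. For every fixed $D$ and all $1\le i\le N$,
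\[
|\E_i\Theta-\E_{i-1}\Theta|\le\frac CN\Big(\sum_tp_{i-1}(j_t,x_t)+n^{-D}\Big).
\]
\end{prop}

\subsection{Proof of Theorem \ref{thm:main} from Proposition \ref{prop:comp}}
We first assume $N\le n^{C_0}$.

\emph{Step 1: small windows.} Fix $j$ and drop it from the notation. Write $\mathsf w(x,u)=\PP_0(|\sigma_j-x|\le u)$. For $x\notin\cX$ we redefine $p_i(x)=0$, and we set $\Theta_x=0$ if $x<x_-$ and $\Theta_x=1$ if $x>x_+$. For $x\in\cX$,
\[
\mathbf 1_{|\sigma_j-x|\le h'}\le\Theta_{x+3h'}-\Theta_{x-3h'} .
\]
By Lemma \ref{lem:gauss}(i), w.h.p.\ under $\PP_0$ we have $x_--h'\le\sigma_j\le x_+$. So the $\E_0$-expectation of the right side is at most $\mathsf w(x,4h')+n^{-D}$. Summing Proposition \ref{prop:comp} gives, for all real $x$,
\[
p_i(x)\le\mathsf w(x,4h')+Cn^{-D}+\frac CN\sum_{i'<i}\big(p_{i'}(x+3h')+p_{i'}(x-3h')\big).
\]
Iterate this $T=\lceil\log n\rceil$ times and use $\binom NjN^{-j}\le1/j!$. With $h''=4Th'$ we get
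\begin{equation}\label{eq:window}
p_i(x)\le e^{2C}\big(\mathsf w(x,h'')+Cn^{-D}\big)+\frac{(2C)^T}{T!}\le C'\big(\mathsf w(x,h'')+n^{-D}\big).
\end{equation}

\emph{Step 2: thresholds in $\cX$.} Under $\PP_0$ and $\PP_N$, the difference between $\E\Theta$ and the probability in the theorem is at most $\sum_tp_0(j_t,x_t)$ and $\sum_tp_N(j_t,x_t)$ respectively. Proposition \ref{prop:comp} and \eqref{eq:window} therefore prove the theorem, with window $h''$, when all $x_t\in\cX$.

\emph{Step 3: other thresholds.} We may assume that all $x_t\ge0$. Move each $x_t\notin\cX$ to the nearest endpoint of $\cX$. By Step 2 with $R=1$, the error this causes and the window probability at the endpoint are both bounded by
\[
C\PP_0(\sigma_{j_t}\ge x_+-h'')+Cn^{-D}\qquad\text{or}\qquad C\PP_0(\sigma_{j_t}\le x_-+h'')+Cn^{-D}.
\]
By Lemma \ref{lem:gauss}(i), the first probability is $O(n^{-D})$, and so is the second if $x_->h''$. If $x_-\le h''$, the second is at most $\PP_0(|\sigma_{j_t}-x_t|\le2h'')$. Since $2h''\le n^{-1/2+3\epsilon}$, this completes the case $N\le n^{C_0}$.

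\emph{Step 4: very large $N$.} Let $N>n^{C_0}$, so that $n=M$. We choose the integer $C_0$ large in terms of $D$, and put $N'=M^{C_0}$. Let $\Xi_N=(H-NI)/(2\sqrt N)$. Its covariance does not depend on $N$, and
\[
|\sigma_j-\sqrt N-\lambda_j(\Xi_N)|\le2\|\Xi_N\|^2/\sqrt N,\qquad \E\|\Xi_N\|^2\le CM^2 .
\]
We use Yurinskii's coupling \cite[Chapter 10]{Pol}. A sum of independent centered vectors $\xi_i\in\R^k$ can be coupled within distance $3\delta$ to a Gaussian vector with the same covariance, outside an event of probability $C\beta(1+|\log\beta|)$. Here $\beta=k\delta^{-3}\sum_i\E|\xi_i|^3$. For $\Xi_N$ and $\delta=1/M$ we have $\beta\le CM^8N^{-1/2}$.

By Weyl's inequality, the vectors $(\sigma_j-\sqrt N)_j$ for the sample sizes $N$ and $N'$ can thus be coupled within $C/M$ in each coordinate, outside an event of probability $M^{-D}$. The same holds for Gaussian columns. The theorem for $N'$, applied at thresholds shifted by $\pm C/M$, implies the theorem for $N$. \qed

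\subsection{Proof of Proposition \ref{prop:comp}}
Remove the $i$-th column. In this subsection $H,G,m,b$ refer to the remaining $k=N-1$ columns. For $z=x^2+\ii axh$ with $x\in\cX$ and $1\le a\le a_0$, put
\[
A=bG(z),\qquad e=b(\Tr G(z)-Mm).
\]
Let $\mathcal A$ be the finite set of these matrices for $x\in\{x_1,\dots,x_R\}$, together with their complex conjugates. They commute with each other. Set
\[
\alpha=n^{-\epsilon/3}\sqrt{n/N},\qquad \gamma=\min\{M^{-1/4}N^{-1/2},\ (MN)^{-1/3}\}.
\]

\begin{lemma}\label{lem:A}
The following hold w.h.p.

(i) For each $A\in\mathcal A$, we have $|e|+\|A\|\le\alpha$ and $|\Tr A|\le C\sqrt{M/N}$.

(ii) For a given real, symmetric, traceless $K$ of fixed order $r$, and all $A_1,A_2,\dots\in\mathcal A$,
\[
\big\|K[A_1,\dots,A_l;|A_{l+1}|^{1/2},\dots,|A_{r-l}|^{1/2}]\big\|\le C\gamma^{r/2}\|K\| .
\]
\end{lemma}

\begin{lemma}\label{lem:moments}
Fix $p$ and condition on $H$. Suppose that Lemma \ref{lem:A}(i) holds, and that (ii) holds for all $K_{r,l}$ with $r\le2p$. For $A_1,\dots,A_p\in\mathcal A$, the expectations of $\prod_{t\le p}(q^TA_tq-\Tr A_t)$ under $\mu$ and under the Gaussian law differ by at most $C/N$.
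\end{lemma}

We first deduce the proposition. Let $q$ be the $i$-th column, and put $Z_a=q^TA_aq-\Tr A_a$, where $A_a$ corresponds to $z_a$. The matrix determinant lemma and interlacing give
\[
\Tr f_x(H+qq^T)-\Tr f_x(H)=\frac1\pi\sum_ac_a\arg\big(1+q^TG(z_a)q\big),\qquad 1+q^TG(z_a)q=\frac{1+e_a+Z_a}{b_a},
\]
with arguments in $[0,\pi)$. Let $Z$ be the vector of the $Z_a$ and their conjugates, for all $x_t$. Condition on $H$ in the event of Lemma \ref{lem:moments}, for all degrees up to a large $p$. This event holds w.h.p.

On $\{|Z|\le1/4\}$, the variables $\cN_{x_t}$ and $\Theta$ are smooth functions of $Z$ whose derivatives are bounded. Let $\mathsf T$ be the Taylor polynomial of $\Theta$ of degree $p$ at $Z=0$. Since $\Theta$ is bounded, $|\Theta-\mathsf T(Z)|\le C|Z|^{p+1}$ for every value of $Z$. By Lemma \ref{lem:poly}, under either law of $q$ this error has mean at most $C\alpha^{p+1}\le Cn^{-D}/N$ for large $p$. By Lemma \ref{lem:moments}, the two means of $\mathsf T(Z)$ differ by at most $C/N$.

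The polynomial $\mathsf T$ is constant unless, for some $t$, the value of $\cN_{x_t}-j_t+1$ at $Z=0$ lies in $[1/3,2/3]$. In that case the true value lies in $[1/4,3/4]$ with conditional probability at least $1/2$. By \eqref{eq:count}, this case has probability at most $2\sum_tp_{i-1}(j_t,x_t)$. The proposition follows. \qed

\begin{proof}[Proof of Lemma \ref{lem:moments}]
Each quadratic form contains two copies of $q$. The expectation is a sum over partitions of these $2p$ copies, with a cumulant attached to each block. Singletons do not contribute. The centering removes every partition with a block consisting of exactly the two copies from one form. The partitions into pairs give the Gaussian expectation.

Consider any other partition, and expand each block of size $r\ge3$ by Lemma \ref{lem:cum}. The block becomes one tensor $K_{r,l}$ and $l$ copies of $I$. We call these copies of $I$, and those from the blocks of size two, \emph{links}. The links join the matrices $A_t$ into closed cycles and into chains whose ends are attached to the tensors.

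A cycle with $t\ge2$ links is a trace bounded by $\alpha^t$. A cycle with one link is bounded by $C\sqrt{M/N}$, and this link comes from a block of size at least three.

A chain $A_1\cdots A_t$ has $t-1$ links. It equals $|A_1|^{1/2}U|A_1|^{1/2}$ with $\|U\|_\op\le\alpha^{t-1}$, and also $\|U\|\le\alpha^{t-1}$ if $t\ge2$. If $t=1$ and both ends are on the same tensor, we keep $A_1$ as an argument of that tensor. In all other cases we place $|A_1|^{1/2}$ at both ends. A full contraction of tensors in which no tensor is contracted with itself is bounded by the product of their Hilbert--Schmidt norms.

We have $\alpha\le\min(1,\sqrt{M/N})$. By Lemma \ref{lem:A}(ii), the term is therefore bounded by $C$ times the product, over the blocks of size $r\ge3$, of
\[
\|K_{r,l}\|\,\gamma^{r/2-l}(M/N)^{l/2}.
\]
For $l\ge1$ this factor is at most $CN^{-r/4}$, since $\gamma\le N^{-1/2}$. For $l=0$ and $r\ge4$ it is at most $C\sqrt M\gamma^2\le C/N$. For $l=0$ and $r=3$ it is at most $C\sqrt M\gamma^{3/2}\le CN^{-1/2}$. By parity, there is either a block of size at least four or two blocks of size three. In both cases the product is $O(1/N)$.
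\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:A}]
(i) By \eqref{eq:id}, $|mb|\le C(MN)^{-1/2}$ and $|1-b|\le C\sqrt{M/N}$. We claim that $|b|\le Cx/\sqrt N$. If $M>2N$, this follows from $x\ge c\sqrt M$. If $M\le2N$, use the equation $kb^2-(z+k-M)b+z=0$, which follows from \eqref{eq:sc}. It gives $|b|\le|z+k-M|/k+\sqrt{|z|/k}$. The claim follows because $|z|\le Cx^2$, $x\le C\sqrt N$ and $|k-M|\le\sigma_-\sigma_++1\le Cx\sqrt N$. Hence
\begin{equation}\label{eq:beta}
\frac{|b|}\eta\le Cn^{-\epsilon}\sqrt{\frac nN},\qquad \frac1s=\frac{|\im b|}\eta\le Cn^{-\epsilon}\frac nN .
\end{equation}
For $M\ge N/4$, the second bound follows from the first. For $M<N/4$, it follows from $|\im b|\le|1-b|$ and $x\ge c\sqrt N$. By Theorem \ref{thm:local}, $|e|\prec|b|/\eta$ and $|\|A\|^2-1/s|\prec|b|^2/\eta^2$. Also $\Tr A=Mmb+e$. This proves (i).

(ii) \emph{The case $M\le n^{18}$.} We use Section \ref{sec:tensor} with $\epsilon/2$ in place of $\epsilon$. Let $\tilde\eta\ge\eta$ be minimal such that $\tilde z=x^2+\ii\tilde\eta$ satisfies $\ell(\tilde z)\ge n^{\epsilon/2}$. Since $\eta\ge h^2\ge1/n$, we have $\tilde z\in\cD_k$. We first check that
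\begin{equation}\label{eq:eta}
\tilde\eta\le n^{2/5}\eta .
\end{equation}
Let $u=x\wedge\log n$. By the definition of $\cX$, the interval $[\sigma_{k,-},\sigma_{k,+}]$ contains an interval of length $u$ within distance $Cu$ of $x$. On it, $\sigma\le Cx$ and $|\sigma^2-x^2|\le Cxu$. The density \eqref{eq:dens} is at least $\pi^{-1}(\sigma_{k,+}/\sigma)^{1/2}\sqrt{(\sigma_{k,+}-\sigma)(\sigma-\sigma_{k,-})}$. So this interval has mass at least
\[
c(\sigma_+/x)^{1/2}n^{1/4}u^{3/2}\ge c\max\{n^\epsilon,\ n^{1/4}u^{3/2}\}.
\]
For $y=n^{2/5}xh$ we have $y^2/(xu)^2\ge n^{-1/5}u^{-2}$. Therefore $\ell(x^2+\ii y)\ge c\min\{n^\epsilon,n^{1/20}u^{-1/2}\}\ge n^{\epsilon/2}$, which proves \eqref{eq:eta}.

By the spectral theorem, $|G(z)|\le C|G(\tilde z)|+C(\tilde\eta/\eta)\im G(\tilde z)$. Lemma \ref{lem:red}(i) then gives $|A|^{1/2}\in C\gamma_0^{1/2}\cB$, where
\[
\gamma_0=|b|\Big(|m(\tilde z)|\log n+\frac{\tilde\eta}\eta\,\omega(\tilde z)\Big).
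\]
By Lemma \ref{lem:m}(i), $|b\,m(\tilde z)|\le C(MN)^{-1/2}$. If $\tilde z\ne z$, then \eqref{eq:beta} gives
\[
|b|\frac{\tilde\eta}\eta\im m(\tilde z)=\frac{|b|n^{\epsilon/2}}{M\eta}\le C(MN)^{-1/2}.
\]
Together with \eqref{eq:eta} and $M\ge n$, this yields $\gamma_0\le Cn^{7/30+\epsilon/2}(MN)^{-1/2}$.

Next write $A=bG(\tilde z)+(z-\tilde z)AG(\tilde z)$. The first term lies in $\gamma_0\cL$. The second equals $|A|^{1/2}U|A|^{1/2}$, where $U=0$ if $\tilde z=z$. Otherwise $\|U\|\le\tilde\eta\|G(\tilde z)\|\le Cn^{\epsilon/4}$ w.h.p., by Theorem \ref{thm:local}. So $A\in Cn^{\epsilon/4}\gamma_0\cL$. Since $n^{\epsilon/4}\gamma_0\le Cn^{1/4}(MN)^{-1/2}\le C\gamma$, Theorem \ref{thm:tensor} gives (ii).

\emph{The case $M>n^{18}$.} Here $N=n$, $|b/z|\le C(MN)^{-1/2}$ and $\eta\ge c\sqrt{M/N}$. Let $X'$ be the matrix of the remaining columns. Then
\[
A=\frac bz\Big(X'(X'^TX'-z)^{-1}X'^T-I\Big),\qquad |A|\le\Big|\frac bz\Big|\Big(I+\frac{X'X'^T}\eta\Big).
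\]
Expand in the columns of $X'$ and use that $K$ is traceless. The norm in (ii) is then at most
\[
C(MN)^{-r/4}n^{5r/4}\max_{0\le j\le r}\ \max_{i_1,\dots,i_j}M^{-j/4}\big\|K[\,;q_{i_1},\dots,q_{i_j},I,\dots,I]\big\| .
\]
Apply Lemma \ref{lem:poly} and \eqref{eq:mom} to each distinct column in turn. The last norm is $\prec M^{j/4}\|K\|$. Since $n^3(MN)^{-1/2}\le\gamma$, the claim follows.
\end{proof}

\section{The extreme eigenvalues}\label{sec:ext}

Theorem \ref{thm:main} and Lemma \ref{lem:gauss}(iii) give Theorem \ref{thm:large}(i) and the bound $Cn^\epsilon n_-^{-1/3}$ in Theorem \ref{thm:small}. That bound is at most $Cn^{-1/700}$ when $d>n^{1/200}$ and $\epsilon$ is small. Corollary \ref{cor} follows from Theorems \ref{thm:large}(i) and \ref{thm:small} and Lemma \ref{lem:gauss}(ii). It remains to treat the case $d\le n^{1/200}$ and to prove Theorem \ref{thm:large}(ii).

\subsection{The hard edge}
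Let $d\le n^{1/200}$, and set
\[
t=\lceil n^{1/10}\rceil,\qquad t'=M-N+t,\qquad \tau=n^{-1+1/50},\qquad \delta=n^{-1/50}.
\]
Almost surely $\ker H_{N-t}$ has dimension $t'$. Let $\Pi$ be the projection onto it. Let $Y$ be the $t'\times t$ matrix with columns $\Pi q_i$, $i>N-t$, in a basis determined by $H_{N-t}$. Put $\hat\sigma=\sqrt{t/N}\,\sigma_{t\wedge t'}(Y)$.

\emph{Step 1: sampling.} Let $Q=(I+X^TX/\tau)^{-1}$. If $H^{(i)}=H-q_iq_i^T$, then $Q_{ii}^{-1}=1+q_i^T(H^{(i)}+\tau)^{-1}q_i$. For $k=N-1$, the density \eqref{eq:dens} is at least $c\sqrt n$ on $[\sqrt\tau/2,\sqrt\tau]$, so $\ell_k(\ii\tau)\ge c\sqrt{n\tau}$. By Theorem \ref{thm:local}, w.h.p.
\[
\Tr(H^{(i)}+\tau)^{-1}\ge\tfrac12\im\Tr(H^{(i)}-\ii\tau)^{-1}\ge c\sqrt{n/\tau}.
\]
Since $\|(H^{(i)}+\tau)^{-1}\|^2\le\tau^{-1}\Tr(H^{(i)}+\tau)^{-1}$, Lemma \ref{lem:poly} gives $\E Q_{ii}^2\le C\tau/n$.

Let $I_J$ be the coordinate projection onto a set $J$ of $t$ column indices. Averaging over a uniformly random $J$, the variance formula for sampling without replacement gives
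\[
\E\Big\|Q^{1/2}\Big(\frac NtI_J-I\Big)Q^{1/2}\Big\|^2\le\frac Nt\sum_i\E Q_{ii}^2\le\frac{Cn\tau}t .
\]
By exchangeability the same bound holds when $J$ consists of the last $t$ indices. So outside an event of probability $Cn^{-1/25}$, we have $\pm(\frac NtI_J-I)\le\delta(I+X^TX/\tau)$. For $0<u\le\tau$ this implies
\[
(1-\delta)X^TX-(1+\delta)u\ \le\ X^TX-u\frac NtI_J\ \le\ (1+\delta)X^TX-(1-\delta)u .
\]
The upper left block of the middle matrix is positive definite, and its Schur complement is $Y^TY-uN/t$. So these two matrices have the same number of negative eigenvalues. Now $\sigma_n^2$ and $(N/t)\hat\sigma^2$ are the $((N-M)_++1)$-th smallest eigenvalues of $X^TX$ and $Y^TY$. It follows that
\begin{equation}\label{eq:samp}
\big|\sigma_n\wedge\sqrt\tau-\hat\sigma\wedge\sqrt\tau\big|\le C\delta\sqrt\tau=Cn^{-1/2-1/100}.
\end{equation}

\emph{Step 2: the kernel is generic.} Take $k=N-t$, and $\epsilon=1/20$ in Section \ref{sec:tensor}. Then $\ell_k(\ii\tau)\ge t'$, so $\ii\tau\in\cD_k$. The density \eqref{eq:dens} is at most $C\sqrt n$, so $\tau\omega\le2\tau|m|\le Ct/n$. As $\Pi\le\tau\im G_k(\ii\tau)$, we get $\Pi\in C\sqrt{t/n}\,\cB_k$.

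A symmetric tensor $T$ of order three is the sum of a traceless tensor of norm at most $\|T\|$ and of $\operatorname{Sym}(I\otimes v)$ with $|v|\le C\|T\|/\sqrt M$. Apply Theorem \ref{thm:tensor} to the traceless part and to $v$, and use $\|\Pi\|=\sqrt{t'}$. For deterministic $T$ this gives
\begin{equation}\label{eq:Pi}
\E\|T[\,;\Pi,\Pi,\Pi]\|\le C(t/n)\|T\| .
\end{equation}

\emph{Step 3: Gaussian approximation.} We use a higher-order Stein kernel, as in \cite{CFP,Fat}. Let $q\sim\mu$ be independent of $\Pi$. The functional $\Lambda\phi=\E[\langle q,\nabla\phi(q)\rangle-\Delta\phi(q)]$ vanishes on polynomials of degree two. Subtract such a polynomial so that $\E\nabla\phi=0$ and $\E\nabla^2\phi=0$. Theorem \ref{thm:KLS} then gives
\[
|\Lambda\phi|\le\sqrt M\big(\|\nabla\phi\|_2+\|\nabla^2\phi\|_2\big)\le C\sqrt M\|\nabla^3\phi\|_2 .
\]
By the Riesz theorem, $\Lambda\phi=\E\langle T(q),\nabla^3\phi(q)\rangle$ for a symmetric tensor field with $\E\|T(q)\|^2\le CM$.

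Condition on $\Pi$. Let $g$ be $1$-Lipschitz, let $\xi$ be standard Gaussian, and put $\phi_u(y)=\E g(\Pi(\sqrt u\,y+\sqrt{1-u}\,\xi))$. Gaussian integration by parts gives
\[
\frac d{du}\E\phi_u(q)=\frac{\Lambda\phi_u}{2u},\qquad \|\nabla^3\phi_u\|\le\frac{Cu^{3/2}}{1-u}.
\]
Moreover $\nabla^3\phi_u$ is invariant under $\Pi^{\otimes3}$. Integrating up to $u=1-1/n$ bounds the Wasserstein distance:
\[
W_1(\Pi q,\Pi\xi)\le C\log n\cdot\E_q\|T(q)[\,;\Pi,\Pi,\Pi]\|+C\sqrt{t/n}.
\]
By \eqref{eq:Pi}, the right side has mean at most $Ctn^{-1/2}\log n$. Given $H_{N-t}$, the columns of $Y$ are independent. So $Y$ can be coupled with a standard Gaussian matrix $Y^w$ in such a way that $\E\|Y-Y^w\|\le Ct^2n^{-1/2}\log n$. Then $\E|\hat\sigma-\hat\sigma^w|\le Cn^{-3/4}\log n$.

For Gaussian $X$, the matrix $Y$ is exactly Gaussian, and \eqref{eq:samp} holds as well. Thus $\sigma_n\wedge\sqrt\tau$ and $\sigma_n^w\wedge\sqrt\tau$ can be coupled within $Cn^{-1/2-1/100}$, outside an event of probability $Cn^{-1/25}$. By Lemma \ref{lem:gauss}(iii), the density of $\sigma_n^w$ is at most $C\sqrt n$, and $\PP(\sigma_n^w\ge\sqrt\tau/2)\le Cn^{-1/200}$. Hence $d_K(\sigma_n,\sigma_n^w)\le Cn^{-1/200}$. This proves Theorem \ref{thm:small}. \qed

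\subsection{Proof of Theorem \ref{thm:large}(ii)}
The isotropic ball has radius $\sqrt{n+2}$, and its uniform measure is the projection of the uniform measure on the sphere of that radius in $\R^{n+2}$. Let $r_i^2$ be i.i.d.\ copies of $\chi^2_{n+2}/(n+2)$, independent of $X$. Then the $r_iq_i$ are standard Gaussian, and $W=\sum_ir_i^2q_iq_i^T$ is a Wishart matrix.

Let $\lambda$ and $\lambda^w$ be the largest eigenvalues of $H$ and $W$. By Theorem \ref{thm:main} and Lemma \ref{lem:gauss}(iii), both are within $n^{1/3+\epsilon/2}$ of $4n$ w.h.p. Let $u$ be a unit top eigenvector of $H$, and let $\perp$ denote the component orthogonal to $u$. Since $|Wu|^2\le\lambda^w\,u^TWu$,
\begin{equation}\label{eq:sharp}
\lambda^w\ge u^TWu+|(Wu)^\perp|^2/\lambda^w .
\end{equation}
Given $X$, the first term has mean $\lambda$, and
\[
\E\big[|(Wu)^\perp|^2\,\big|\,X\big]=\frac2{n+2}\sum_i\langle u,q_i\rangle^2|q_i^\perp|^2 .
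\]
Put $v_i=q_i/|q_i|$. W.h.p., $|q_i|^2\ge0.99n$ and
\[
\lambda\langle u,v_i\rangle^2\le v_i^THv_i=|q_i|^2+\sum_{j\ne i}\langle q_j,v_i\rangle^2\le2.1n .
\]
So $|q_i^\perp|^2\ge0.45n$ for all $i$. As $\sum_i\langle u,q_i\rangle^2=\lambda$, the conditional mean above is at least $3n$ w.h.p. All variables involved have polynomially bounded moments, and $\lambda^w\le5n$ w.h.p. Taking expectations in \eqref{eq:sharp} gives
\[
\int\big(\PP(\lambda\le y)-\PP(\lambda^w\le y)\big)\,dy=\E\lambda^w-\E\lambda\ge\tfrac12 .
\]
The region $|y-4n|>n^{1/3+\epsilon/2}$ contributes $o(1)$. So the integrand exceeds $n^{-1/3-\epsilon}$ somewhere. \qed

\appendix

\section{Proofs of the lemmas in Section \ref{sec:prelim}}

\begin{proof}[Proof of Lemma \ref{lem:poly}]
The argument is standard; see \cite{AW}. The Poincar\'e inequality implies $\|g-\E g\|_p\le C_p\|\nabla g\|_p$ for scalar $g$. Apply this to $g=\|f-\E f\|$. Its mean is at most $C\|\nabla f\|_2$, by the Poincar\'e inequality for each coordinate of $f$. We get
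\[
\|f-\E f\|_p\le C\|\nabla f\|_p\le C\|\E\nabla f\|+C\|\nabla f-\E\nabla f\|_p ,
\]
and we iterate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cum}]
Let $\psi(y)=\log\E e^{\langle y,q\rangle}$, and define $\mathsf A_j(q)=\nabla_y^je^{\langle y,q\rangle-\psi(y)}|_{y=0}$. For $j\ge1$ and a symmetric tensor $T$, the polynomial $\langle T,\mathsf A_j(q)\rangle$ and its derivatives of order less than $j$ have mean zero. Its $j$-th derivative is $j!\,T$. By Lemma \ref{lem:poly}, its $L^2$ norm is at most $C\|T\|$. By duality, $\|\E[g\mathsf A_j]\|\le C\|g\|_2$ for every scalar $g$.

For $g=\langle v,q\rangle$ we have $\E[g\mathsf A_j]=\kappa_{j+1}(v,\cdot)$. Hence $\|\kappa_r(v,\cdot)\|\le C|v|$ for $r\ge2$, and $\|\kappa_r\|\le C\sqrt M$. (This bound also appears in \cite{BKL}, as a step towards Theorem \ref{thm:KLS}.)

For $g=|q|^2-M$ we have $\|g\|_2\le C\sqrt M$ and
\[
\E[g\mathsf A_{r-2}]=\tr\kappa_r+\nabla^{r-2}|\nabla\psi|^2(0).
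\]
The last term is a bounded sum of contractions of two cumulants over one index. Each has norm at most $C\sqrt M$, by the previous paragraph. So $\|\tr\kappa_r\|\le C\sqrt M$.

Identify a symmetric tensor $T$ of order $r$ with the polynomial $\langle T,y^{\otimes r}\rangle$. Traceless tensors correspond to harmonic polynomials. The decomposition in the lemma is the classical expansion $\sum_l|y|^{2l}h_{r-2l}$ into harmonic polynomials, and its terms are orthogonal. Up to constants depending only on the orders, $\tr$ is the Laplacian and its adjoint is multiplication by $|y|^2$. We have
\[
\Delta(|y|^{2l}h_j)=2l(M+2j+2l-2)|y|^{2l-2}h_j .
\]
It follows that $\||y|^{2l}h_j\|^2\asymp M^l\|h_j\|^2$. Therefore
\[
\|K_{r,0}\|\le\|\kappa_r\|,\qquad \sum_{l\ge1}M^{l+1}\|K_{r,l}\|^2\le C\|\tr\kappa_r\|^2\le CM . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:m}]
(i) By \eqref{eq:sc}, $\phi=-1/m$ equals $\frac12(z+M-k+g)$, where $g^2=(z-\sigma_{k,+}^2)(z-\sigma_{k,-}^2)$. Since $\im\phi\ge\eta$, we have $\im g\ge\eta$. The identity $2(\im g)^2=|g^2|-\re g^2$ shows that $\im g$, and hence $\im\phi$, increases with $\eta$.

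Put $a=(E-M-k)^2-4kM$. Then $(\re g)^2=a+(\im g)^2-\eta^2$, and $\re g$ has the sign of $E-M-k$. So $\re g$ is within $\im g$ of $\operatorname{sgn}(E-M-k)\sqrt{a_+}$. Thus $|\re\phi-c(E)|\le\im\phi$ for a number $c(E)$ independent of $\eta$. It follows that $|\phi|\asymp|c(E)|+\im\phi$, which is increasing in $\eta$.

(ii) By symmetry we may take $z,z'\in\C^+$. Let $\rho$ be their hyperbolic distance. By the Schwarz--Pick lemma, $m$ does not increase hyperbolic distances. The functions $\log|\cdot|$ and $\log\im$ are $1$-Lipschitz for this distance. So the ratios are at most $e^\rho\le|z-\bar z'|^2/(\eta\eta')$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
(i) By \cite[Theorem II.13]{DS}, each of the events $\sigma_1^w\ge\sigma_++u$ and $\sigma_n^w\le\sigma_--u$ has probability at most $e^{-u^2/2}$. By \cite[Theorem 1.1]{RV}, $\PP(\sigma_n^w\le u\sigma_-)\le(Cu)^{d+1}+e^{-cn}$. If $\sigma_-\ge n^{-1/2+\epsilon}$, then $d\ge n^\epsilon$.

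(ii) The upper edge limit holds jointly for any fixed number of eigenvalues and for every aspect ratio \cite[Theorem 1.4]{RRV}. The lower edge limit is due to \cite{RRV} when $\liminf d/n>0$; see \cite[Theorem B]{LVX}. When $d\to\infty$ and $d/n\to0$, it is \cite[Theorem 1]{LVX}. For fixed $d$ it is due to \cite{Ede,RR}. A general sequence with $d\to\infty$ is handled by passing to subsequences.

(iii) The joint density of the $\sigma_j^w$ is proportional to
\[
\prod_j\sigma_j^de^{-\sigma_j^2/2}\prod_{i<j}(\sigma_i-\sigma_j)(\sigma_i+\sigma_j)\qquad\text{on }\{\sigma_1>\dots>\sigma_n>0\}.
\]
This is log-concave, so each $\sigma_j^w$ has a log-concave density. Consider the variables $n^{1/6}(\sigma_j^w-\sigma_+)$ for fixed $j$, and $n^{1/2}n_-^{-1/3}(\sigma_n^w-\sigma_-)$. By the limit theorems quoted in (ii), any sequence with $n\to\infty$ has a subsequence along which they converge to nondegenerate laws. So they are tight, and their variances are bounded below. A log-concave density on $\R$ is bounded by the inverse of its standard deviation. A tight family of log-concave laws has uniformly exponential tails. Since $\sigma_-\le dn^{-1/2}$, all the claims follow.
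\end{proof}

\end{document}
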